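\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\bs}{\bar\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\op}{\operatorname}
\newcommand{\td}{\op{td}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{There are no Nikulin orbifolds in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

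\begin{document}
\begin{abstract}
We prove that on an irreducible holomorphic symplectic manifold of dimension at least ten, of arbitrary deformation type, no symplectic automorphism of finite order has a fixed component of codimension two. Hence all finite symplectic quotients are terminal in these dimensions, and the construction of Nikulin orbifolds has no analogue there.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Together with tori and Calabi--Yau manifolds, irreducible holomorphic symplectic (IHS) manifolds are the building blocks of compact Ricci-flat K\"ahler geometry \cite{Beauville}. Two infinite series and two sporadic deformation types are known, and nobody knows whether the list is complete.

One of the oldest ways to look for further examples, smooth or singular, is due to Fujiki \cite{Fujiki}. One divides by a finite group of symplectic automorphisms and resolves the singularities of codimension two. Applied to an involution of a fourfold of $K3^{[2]}$ type, this gives the Nikulin orbifolds, whose lagrangian fibrations were classified by Nanni \cite{Nanni}. Many other orbifolds arise in the same way \cite{Menet,BGMM}, and sometimes the result is even smooth \cite{Floccari}. The procedure gives more than the bare quotient exactly when the group contains an element of the following kind.

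\begin{defin}
A \textnormal{symplectic reflection} of an IHS manifold is a symplectic automorphism of finite order whose fixed locus has a component of codimension two.
\end{defin}

\begin{rmk}
Reflections exist in dimensions $2$, $4$ and $6$; see Section~\ref{sec:examples}. In higher dimension they have been excluded in specific deformation types. Bertini, Grossi, Mauri and Mazzon \cite{BGMM} treat the induced automorphisms of Hilbert schemes and generalised Kummer varieties. Kamenova, Mongardi and Oblomkov \cite{KMO} describe fixed loci of involutions in these two deformation types. Manifolds of type OG10 have no nontrivial symplectic automorphism of finite order \cite{GGOV}. These results rest on explicit models or on explicit lattices.
\end{rmk}

It is natural to ask whether the absence of examples in high dimension is an accident of the manifolds we happen to know. Our main result says that it is not.

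\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro}
Let $X$ be an IHS manifold of dimension at least $10$. Then $X$ has no symplectic reflection.
\end{thm}

Thus, in these dimensions, the quotient $X/G$ by a finite symplectic group is always $\Q$-factorial and terminal. If $G\neq1$, it is never bimeromorphic to an IHS manifold (Corollaries~\ref{cor:terminal} and~\ref{cor:nonew}). We assume nothing on the deformation type or on $b_2(X)$. In particular the theorem covers $b_2=3$ and $b_2=4$, where the recently proved SYZ conjecture \cite{EngelMauri,OpenAI} need not provide any fibration.

We fall one step short of the optimal bound: \emph{dimension $8$ remains undecided}. Remark~\ref{rmk:eight} shows that our constraints do not suffice there.

\medskip

The hard case is that of an involution. Let $Z$ be a fixed component of codimension two, with normal bundle $N$, and let $Y$ be the would-be Nikulin orbifold. The square of the exceptional divisor of $Y$ is controlled from two sides. A pointwise inequality for the curvature of $Z$ and $N$ makes it small. The Hodge--Riemann relations on $Y$ prevent the Riemann--Roch polynomial from dropping quickly over such a short range. In dimension at least $12$ these facts force $\chi(Z,N)$ to take a value which is impossible because of its sign or its parity. Dimension $10$ takes one more step.

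The main result that we quote is the identity for $\td^{1/2}$ of Nieper-Wi\ss kirchen \cite{Nieper} and Jiang \cite{Jiang}, which extends work of Hitchin and Sawon \cite{HitchinSawon}. Proposition~\ref{prop:RR} refines Jiang's expansion of the Riemann--Roch polynomial in Chebyshev polynomials. It follows his method, with the dual Beauville--Bogomolov class used as in \cite{BeckmannSong}, and it can be read as a computation for the Lie algebra of \cite{LL}. Lemma~\ref{lemma:vanishing} is Verbitsky's vanishing theorem \cite{VerbitskyVanishing}, which we reprove for orbifolds. The Gaussian average in Lemma~\ref{lemma:positive} is a form of L\'evy's area formula, familiar from \cite{Bismut}.

\subsection{Notation}
Throughout, $X$ is an IHS manifold of dimension $2n$ with symplectic form $\sigma$, and $m=n-1$. Given a symplectic reflection $g$, we let $Z$ be a component of codimension two of its fixed locus. It is a symplectic submanifold of dimension $2m$. Its normal bundle $N$ is symplectic of rank two, with Chern roots $\pm x$. Even power series in $x$ are evaluated by means of $x^2=-c_2(N)$.

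A \emph{symplectic orbifold} is a compact connected K\"ahler orbifold $Y$ whose holomorphic $2$-forms are the multiples of a form $\sigma$ which is nondegenerate in the orbifold charts. Cohomology has complex coefficients, and bundles and characteristic classes are meant in the orbifold sense. We write $v_Y=\td^{1/2}(Y)$, and likewise $v_X$ and $v_Z$.

Let $U_k$ be the Chebyshev polynomials of the second kind. We use the normalised Gegenbauer polynomials
\[
G_d(t)=U_{d+1}'(t)/U_{d+1}'(1).
\]
For instance $G_1=t$, $G_3=(8t^3-3t)/5$ and $G_5=(24t^5-20t^3+3t)/7$.

\section{Preliminaries}

\subsection{Examples of reflections}\label{sec:examples}
On a K3 surface, every nontrivial symplectic automorphism of finite order is a reflection. A symplectic involution of a fourfold of $K3^{[2]}$ type fixes a K3 surface and $28$ points \cite{Camere,Mongardi}. Generalised Kummer fourfolds carry reflections of order $2$, and some of them carry reflections of order $3$ \cite{BGMM}. On a generalised Kummer sixfold, the involution induced by $-1$ fixes a fourfold of $K3^{[2]}$ type \cite{KMO,Floccari}.

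\subsection{Symplectic orbifolds}
Let $Y$ be a symplectic orbifold of dimension $2n$. Hodge theory holds on $Y$ \cite{Baily}, and each K\"ahler class contains a Ricci-flat orbifold metric \cite{Campana}. The form $\sigma$ is parallel for this metric, which is therefore hyperk\"ahler.

Let $\Lambda\colon H^{p,q}(Y)\to H^{p-2,q}(Y)$ be contraction with the bivector $\sigma^{-1}$, normalised by $\Lambda\sigma=n$. It commutes with multiplication by $\bs$, and $[\Lambda,\sigma]=n-p$ on $H^{p,q}$. So $\sigma$ and $\Lambda$ generate an action of $\mathfrak{sl}_2$.

For $\alpha\in H^{1,1}(Y)$, the operator $D_\alpha=[\Lambda,\alpha]$ is contraction with the class in $H^1(Y,T_Y)$ that corresponds to $\alpha$. It is a derivation commuting with $\Lambda$, and
\[
D_\alpha\sigma=-\alpha,\qquad D_\alpha\bs=0,\qquad D_\alpha\beta=q(\alpha,\beta)\bs\quad(\beta\in H^{1,1}).
\]
The last formula defines a symmetric form $q$. It follows that
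\begin{equation}\label{eq:conj}
\Lambda\bigl(\exp(\alpha)\gamma\bigr)=\exp(\alpha)\bigl(\Lambda+D_\alpha+\tfrac12q(\alpha)\bs\bigr)\gamma.
\end{equation}

The Chern classes of $Y$ are killed by every $D_\alpha$. Indeed, let $\kappa$ be a $\bar\partial$-closed $(0,1)$-form with values in $T_Y$, and let $R$ be the curvature of a K\"ahler metric. By the symmetries of $R$ one has $\kappa\lrcorner R=\pm\bar\partial(\nabla^{1,0}\kappa)$. Hence $\kappa\lrcorner\op{tr}R^k$ is $\bar\partial$-exact.

For $\gamma\in H^{2k,2k}(Y)$ put
\begin{equation}\label{eq:bracket}
\br\gamma:=\frac1{(n-k)!}\int_Y\gamma\,(\sigma\bs)^{n-k}=\frac1{k!\,n!}\int_Y(\Lambda^k\gamma)\,\sigma^n\bs^{n-k}.
\end{equation}
The second equality is symplectic linear algebra. We have $\br1>0$ and $q(\alpha)=\br{\alpha^2}/\br1$, so $q$ is a positive multiple of the Beauville--Bogomolov--Fujiki form. Applying \eqref{eq:conj} $n$ times, and \eqref{eq:bracket} in top degree, gives the Fujiki relation
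\begin{equation}\label{eq:fujiki}
\int_Y\gamma\exp(\alpha)=\br\gamma\,\frac{(q(\alpha)/2)^{n-k}}{(n-k)!}\qquad\text{if }\gamma\in H^{2k,2k},\ D_\alpha\gamma=0.
\end{equation}

If $\omega$ is the K\"ahler class of a hyperk\"ahler metric, then $D_\omega$ and its complex conjugate generate the complexified action of $SU(2)$ on harmonic forms. So a real class killed by $D_\omega$ has an $SU(2)$-invariant harmonic representative.

\begin{lemma}[{cf.\ \cite{VerbitskyVanishing}}]\label{lemma:vanishing}
Let $L$ be a line bundle on $Y$ with $\int_Yc_1(L)\,\omega^{2n-1}<0$ for some K\"ahler class $\omega$. Then $H^i(Y,L)=0$ for $i<n$.
\end{lemma}
\begin{proof}
Take the hyperk\"ahler metric in the class $\omega$, and a metric on $L$ with harmonic Chern form. Write this form as $\lambda\omega+\eta$ with $q(\omega,\eta)=0$. Then $\eta$ is $SU(2)$-invariant, hence primitive, and so $\lambda<0$.

The $(0,*)$-forms make up the spinor bundle. On $L$-valued $(0,i)$-forms the Lichnerowicz formula reads
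\[
2\Delta_{\bar\partial}=\nabla^*\nabla+C_\eta+\lambda'(i-n).
\]
Here $\lambda'$ is a positive multiple of $\lambda$, and the last two terms are the Clifford actions of the two parts of the curvature of $L$. Lift the complex structure $J\in SU(2)$ to a parallel unitary automorphism of the spinor bundle. This lift commutes with $\nabla^*\nabla$ and $C_\eta$, and anticommutes with the Clifford action of $\omega$. Conjugating by it shows that $\nabla^*\nabla+C_\eta-\lambda'(i-n)\geq0$. Therefore $\Delta_{\bar\partial}\geq\lambda'(i-n)$, which is positive for $i<n$.
\end{proof}

\subsection{The Riemann--Roch polynomial}
We quote the following result for manifolds only.

\begin{thm}[{\cite{Nieper}, \cite[Section 3]{Jiang}}]\label{thm:wheel}
If $X$ is an IHS manifold, then $\Lambda v_X=a_X\,\bs\,v_X$ in $H^*(X)$, where $a_X=\br{c_2(X)}/(24\br1)>0$.
\end{thm}

\begin{prop}\label{prop:RR}
Let $Y$ be a symplectic orbifold of dimension $2n$ such that $\Lambda v_Y=a\bs v_Y$ for some $a>0$. Let $e\in H^{1,1}(Y,\R)$ satisfy $q(e)<0$, and put $\eps=-q(e)/(4a)$. Then for all $s\in\C$
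\[
\int_Yv_Y\exp(se)=A\,(1-2\eps s^2)^n,\qquad\int_Yv_Y^2\exp(se)=P(1-\eps s^2),
\]
where $A>0$ and
\[
P=c_nG_n+c_{n-2}G_{n-2}+\cdots,\qquad c_n>0,\quad c_d\geq0.
\]
\end{prop}
\begin{proof}
Put $u=s^2q(e)/2=-2a\eps s^2$. By \eqref{eq:conj}, the operator $\Lambda$ acts on $v_Y\exp(se)$ as multiplication by $(a+u)\bs$. The first formula now follows from \eqref{eq:bracket} with $k=n$.

For the second, let $W$ be the real plane spanned by $e$ and a K\"ahler class $\omega$. The form $q$ has signature $(1,1)$ on $W$. Choose an orthogonal basis $\alpha_1,\alpha_2$ and set
\[
\qq=2\sigma\bs+\alpha_1^2/q(\alpha_1)+\alpha_2^2/q(\alpha_2).
\]
Call a real class in $\bigoplus_kH^{2k,2k}$ \emph{invariant} if it is killed by $D_\alpha$ for all $\alpha\in W$. Invariant classes form a ring containing $v_Y$ and $\qq$. If $\gamma\in H^{p,*}$ is killed by these $D_\alpha$, then
\begin{equation}\label{eq:Lq}
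\Lambda(\qq\gamma)=\qq\,\Lambda\gamma+2(n-p+1)\,\bs\gamma.
\end{equation}
Iterating this and using \eqref{eq:bracket}, we obtain
\begin{equation}\label{eq:qbracket}
\br{\qq\gamma}=2(n-k+1)\br\gamma\qquad\text{for invariant }\gamma\in H^{2k,2k},\ k<n.
\end{equation}

Let $w\in H^{2i,2i}$ be invariant and nonzero, with $\Lambda w=0$. By $\mathfrak{sl}_2$-theory, $d:=n-2i\geq0$ and $\sigma^{d+1}w=0$. As $w$ is real, also $\bs^{d+1}w=0$. From \eqref{eq:Lq} we get
\[
\Lambda(\qq^lw)=2l(d+2-l)\,\bs\qq^{l-1}w.
\]
In particular $\Lambda^d(\bs\qq^dw)=0$. Since $\Lambda^d$ is injective on $H^{n+d,*}$, this gives $\bs\qq^dw=0$. Therefore the invariant class
\[
\Phi(w)=\sum_{l=0}^d\Bigl(\frac a2\Bigr)^l\frac{(d+1-l)!}{l!\,(d+1)!}\,\qq^lw
\]
solves the equation $\Lambda\gamma=a\bs\gamma$. The lowest term of any solution is killed by $\Lambda$. Subtracting successively, we can thus write
\[
v_Y=\sum_{2i\leq n}\Phi(w_i),\qquad w_i\in H^{2i,2i}\text{ invariant},\quad\Lambda w_i=0,\quad w_0=1.
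\]

For $i>i'$ we have $\br{w_iw_{i'}}=0$, because $\sigma^{n-2i+1}w_i=0$. Moreover $\br{w_i^2}\geq0$. To see this, take the hyperk\"ahler metric in the class $\omega$. The class $w_i$ is $SU(2)$-invariant, so it has type $(2i,2i)$ for the complex structure whose K\"ahler form is a positive multiple of $\sigma+\bs$. It is primitive for this form, being killed by $\Lambda$ and $\bar\Lambda$. The Hodge--Riemann relations then give $\int_Yw_i^2(\sigma+\bs)^{2n-4i}\geq0$.

By \eqref{eq:fujiki} and \eqref{eq:qbracket}, only the squares $\Phi(w_i)^2$ contribute to $\int_Yv_Y^2\exp(se)$. For $w=w_i$ and $l\leq d$, the same formulas give
\[
\int_Y\qq^lw^2\exp(se)=\br{w^2}\,\frac{2^l(d+1)!}{(d+1-l)!}\,\frac{u^{d-l}}{(d-l)!}.
\]
Now use $\sum_{l_1+l_2=l}\binom{\mu+l_1}{l_1}\binom{\mu+l_2}{l_2}=\binom{2\mu+l+1}{l}$ with $\mu=d+1-l$, and put $j=d-l$. The result is
\[
\int_Y\Phi(w)^2\exp(se)=\frac{a^d\br{w^2}}{(d+1)!}\sum_{j=0}^d(j+1)\binom{d+j+3}{2j+3}\Bigl(\frac ua\Bigr)^j.
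\]
Since $U_{d+1}(1+z/2)=\sum_j\binom{d+j+2}{2j+1}z^j$, the sum equals $\frac12U'_{d+1}(1+u/2a)$. This is a positive multiple of $G_d(1-\eps s^2)$.
\end{proof}

\subsection{A curvature inequality}

\begin{lemma}\label{lemma:positive}
Let $Z\subset X$ be a codimension two fixed component of a symplectic reflection. For every real $\tau>0$,
\[
\int_Zv_Z\,\frac{\sin(\tau x)}{x}\geq0.
\]
\end{lemma}
\begin{proof}
Choose an invariant K\"ahler class on $X$. The reflection preserves the corresponding hyperk\"ahler structure. So $Z$ is a totally geodesic hyperk\"ahler submanifold, and the splitting $T_X|_Z=T_Z\oplus N$ is parallel. The curvature of $T_X$ is an $SU(2)$-invariant $2$-form \cite{VerbitskyBundles}. The same then holds for the curvatures of $T_Z$ and $N$. Multiply these by $\ii/2\pi$, so that they represent the Chern roots, and call them $\Theta_Z$ and $\Theta_N$.

Work at one point of $Z$. A real $SU(2)$-invariant $2$-form $F$ has type $(1,1)$, and $J$ changes the sign of the associated Hermitian form. Its $2m$ eigenvalues therefore come in opposite pairs, and $(-1)^mF^{2m}\geq0$. In other words, the top-degree part of $\exp(\ii F)$ is nonnegative.

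Let $\xi_1,\dots,\xi_r$ be standard complex Gaussian vectors in $T_Z$, and let $\eta$ be uniformly distributed on the unit sphere of $N$, all independent. We apply the preceding observation to
\[
F=\tau\,(\Theta_N\eta,\eta)+\sum_{l=1}^r\frac{(\Theta_Z\xi_l,\xi_l)}{2\pi l}.
\]
Two elementary averages are needed:
\[
\EE\exp\bigl(\ii b(\Theta_Z\xi_l,\xi_l)\bigr)=\det(1-\ii b\,\Theta_Z)^{-1},\qquad\EE\exp\bigl(\ii\tau(\Theta_N\eta,\eta)\bigr)=\frac{\sin(\tau x)}{\tau x}.
\]
They hold for Hermitian matrices, traceless of size two in the second case. So they hold as power series in the entries, and thus for matrices of $2$-forms. If $\pm x_1,\dots,\pm x_m$ are the Chern roots of $T_Z$, we conclude that the Chern--Weil form of
\[
\frac{\sin(\tau x)}{\tau x}\prod_{k=1}^m\prod_{l=1}^r\Bigl(1+\frac{x_k^2}{4\pi^2l^2}\Bigr)^{-1}
\]
has nonnegative top-degree part. Integrate over $Z$ and let $r\to\infty$. The double product tends to $\prod_k\frac{x_k/2}{\sinh(x_k/2)}=v_Z$.
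\end{proof}

\section{Exclusion of reflections}

Fixed loci of symplectic automorphisms of finite order are symplectic, so a nontrivial power of a reflection is again a reflection. It is therefore enough to consider prime orders. Odd primes are treated in Section~\ref{sec:odd}. In Section~\ref{sec:inv} we turn an involution into a set of conditions on the polynomial $P$. The estimates of Section~\ref{sec:estimates} will show that these conditions are incompatible.

\subsection{Reflections of odd order}\label{sec:odd}

\begin{lemma}\label{lemma:odd}
If $n\geq3$, then $X$ has no symplectic reflection of odd prime order $p$.
\end{lemma}
\begin{proof}
The quotient by such a reflection has transversal $A_{p-1}$ singularities along $Z$. Resolving them minimally gives a symplectic orbifold $Y$. The two eigenvalues of $g$ on $N$ are distinct, so monodromy along $Z$ does not reverse the chain of exceptional curves. The exceptional locus is thus a chain $E_1,\dots,E_{p-1}$ of $\PP^1$-bundles over $Z$, contained in the smooth locus of $Y$.

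The intersection $E_1\cap E_2\cong Z$ has trivial canonical bundle. By adjunction,
\[
E_1E_2(E_1+E_2)=0\quad\text{in }H^6(Y).
\]
Integrating $E_iE_j(\sigma\bs)^{n-1}$ shows that $-q(E_i,E_j)$, for $i,j\leq2$, is a positive multiple of the Cartan matrix $A_2$. Let $(\xi_1,\xi_2)$ be a centred real Gaussian vector with this covariance.

As $n\geq3$, formulas \eqref{eq:conj} and \eqref{eq:bracket} give $\br{\alpha^6}=15q(\alpha)^3\br1$ for $\alpha\in H^{1,1}$. Sixth powers span the binary sextics, so
\[
\br{f(E_1,E_2)}=-\br1\,\EE f(\xi_1,\xi_2)
\]
for every binary sextic $f$. Take $f=\bigl(\xi_1\xi_2(\xi_1+\xi_2)\bigr)^2$. Then the left side vanishes and the right side is negative.
\end{proof}

\subsection{Involutions}\label{sec:inv}
Let now $n\geq3$ and let $g$ be a reflection of order two. Let $\beta\colon\tilde X\to X$ be the blow-up of $Z$, with exceptional divisor $\tilde E=\PP(N)$. Put
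\[
\pi\colon\tilde X\longrightarrow Y=\tilde X/g,\qquad E=\pi(\tilde E)\cong\tilde E.
\]
Near $E$ the space $Y$ is smooth. Elsewhere we give it the orbifold structure of the quotient. It is the crepant resolution of $X/g$ along $Z$, and hence a symplectic orbifold as in \cite{Fujiki}; the K\"ahler property follows from \cite{Varouchas}. Other fixed components of $g$ are left untouched.

We identify $H^*(Y)$ with $H^*(\tilde X)^g$, which contains $H^*(X)^g$. Let $e=[\tilde E]=\frac12[E]$. On $\tilde E$, the class $e$ has degree $-1$ on the fibres and satisfies $e^2=x^2$. So for $\gamma\in H^*(X)^g$ and an even power series $\phi$ with $\phi(0)=0$,
\begin{equation}\label{eq:push}
\int_Y\gamma\,\phi(e)=-\frac12\int_Z\gamma\,\frac{\phi(x)}{x^2}.
\end{equation}
Taking $\gamma=(\sigma\bs)^{n-1}$ and $\phi(e)=e^2$ shows that $q(e)<0$.

\begin{lemma}\label{lemma:v}
We have $v_X=v_Y\cosh(e/2)$, and $\Lambda v_Y=a\bs v_Y$ for some $a>0$.
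\end{lemma}
\begin{proof}
Since $\det N$ is trivial, the cokernel of $T_{\tilde X}\to\beta^*T_X$ is $\OO_{\tilde E}(-\tilde E)$. The cokernel of $T_{\tilde X}\to\pi^*T_Y$ is $\OO_{\tilde E}(2\tilde E)$. Hence, in $K$-theory,
\[
\pi^*T_Y=\beta^*T_X+\OO(2\tilde E)+\OO(-2\tilde E)-\OO(\tilde E)-\OO(-\tilde E).
\]
This gives $v_Y=v_X\cdot\frac{e}{\sinh e}\cdot\frac{\sinh(e/2)}{e/2}$, which is the first claim.

The inclusion $H^*(X)^g\subset H^*(Y)$ preserves Hodge types and commutes with $\sigma$. It is therefore a map of $\mathfrak{sl}_2$-modules, and commutes with $\Lambda$. By Theorem~\ref{thm:wheel}, \eqref{eq:conj} and $D_ev_Y=0$,
\[
a_X\bs\,v_Y\cosh(e/2)=\Lambda v_X=\cosh(e/2)\bigl(\Lambda v_Y+\tfrac18q(e)\bs v_Y\bigr).
\]
As $\cosh(e/2)$ is invertible, the second claim holds with $a=a_X-q(e)/8$.
\end{proof}

So Proposition~\ref{prop:RR} applies to $Y$ and $e$. With $\eps$, $A$ and $P$ as in its statement, set
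\[
t_j=1-j^2\eps,\qquad T_j=P(t_j)\qquad(j=0,1,2,3).
\]
Observe that $v_X|_Z=v_Z\frac{x/2}{\sinh(x/2)}$. Hence Lemma~\ref{lemma:v} and \eqref{eq:push} give, for $k=1,2$ and $s\in\C$,
\begin{equation}\label{eq:difference}
\int_Yv_Y^k\bigl(\cosh((s-1)e)-\cosh((s+1)e)\bigr)=\int_Zv_Z^k\Bigl(\frac x{\sinh x}\Bigr)^{k-1}\frac{\sinh(sx)}x.
\end{equation}
The integrals in Proposition~\ref{prop:RR} are even in $s$, so they compute the left side.

\begin{prop}\label{prop:small}
One has $\eps\leq\frac12\sin^2(\pi/n)$.
\end{prop}
\begin{proof}
Take $k=1$ and $s=\ii\tau$ in \eqref{eq:difference}, with $\tau>0$. By Lemma~\ref{lemma:positive},
\[
2A\op{Im}\bigl(w(\tau)^n\bigr)=\int_Zv_Z\,\frac{\sin(\tau x)}x\geq0,\qquad w(\tau)=1+2\eps(\tau+\ii)^2.
\]
The point $w(\tau)$ lies in the upper half-plane, and its argument tends to $0$ as $\tau\to\infty$. By continuity, $\arg w(\tau)\leq\pi/n$ for all $\tau>0$. Letting $\tau\to0$ shows that $2\eps<1$, because $n\geq3$. Finally, for $\tau^2=\frac1{2\eps}-1$ we have $w(\tau)=4\eps\tau(\tau+\ii)$. Thus $\sin^2(\arg w(\tau))=1/(1+\tau^2)=2\eps$.
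\end{proof}

\begin{prop}\label{prop:values}
The numbers $T_j$ satisfy the following conditions.
\begin{enumerate}
\item $T_0+T_1=n+1$.
\item If $n$ is even, then $T_1-T_3\leq0$.
\item If $n$ is odd, then $T_1-T_3$ is an even integer $\geq0$, and $T_1+T_2$ is an integer $\leq1$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lemma:v},
\[
n+1=\chi(\OO_X)=2\int_Yv_Y^2\cosh^2(e/2)=\int_Yv_Y^2(1+\cosh e)=T_0+T_1.
\]
Formula \eqref{eq:difference} with $k=2$ and $s=1,2$, together with Riemann--Roch on $Z$, gives
\[
T_0-T_2=\chi(\OO_Z),\qquad T_1-T_3=\chi(Z,N).
\]

Let $L$ be the orbifold line bundle on $Y$ defining the double cover $\pi$. It satisfies $L^2=\OO(-E)$ and $L|_E=\OO_{\PP(N)}(1)$. By Lemma~\ref{lemma:vanishing}, $H^i(Y,L^j)=0$ for $i<n$ and $j\geq1$. Consider the sequences
\[
0\longrightarrow L^{j+2}\longrightarrow L^j\longrightarrow L^j|_E\longrightarrow0.
\]

For $j=1$, using $N\cong N^\vee$, we find $H^i(Z,N)=0$ for $i<m$. By Serre duality the same holds for $i>m$. So $\chi(Z,N)=(-1)^mh^m(Z,N)$, which proves (2). If $m$ is even, Serre duality and the skew form on $N$ give a nondegenerate skew form on $H^m(Z,N)$. Its dimension is then even.

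For $j=0$, we find that $H^i(\OO_X)=H^i(\OO_Y)\to H^i(\OO_Z)$ is bijective for $i<m$ and injective for $i=m$. If $m$ is even, Serre duality yields $\chi(\OO_Z)\geq m+1=n$. Hence $T_1+T_2=n+1-\chi(\OO_Z)\leq1$.
\end{proof}

\subsection{Estimates for the polynomials $G_d$}\label{sec:estimates}
This part is elementary. With $M=d+2$, the definition of $G_d$ gives
\begin{equation}\label{eq:G}
G_d(\cos\theta)=\frac{3K(\theta)}{(M^2-1)\sin^2\theta},\qquad K(\theta)=\frac{\sin M\theta\,\cot\theta}{M}-\cos M\theta.
\end{equation}
The polynomial $G_d$ has the parity of $d$, and all its zeros are simple and lie in $(-1,1)$. For $d\geq2$ let $z_d$ be the largest zero. Then $G_d$ increases on $[z_d,1]$. The zeros interlace, so $z_d$ increases with $d$, starting from $z_2>0.4$ and $z_3>0.61$. Put
\[
\mu_d=\max_{|t|\leq z_d}|G_d(t)|,\qquad\gamma_d=G_d\Bigl(\cos\frac\pi M\Bigr)=\frac3{(M^2-1)\sin^2(\pi/M)}.
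\]

We record the shape of $G_5$, which is found by solving two biquadratic equations. Its positive zeros are $0.442\ldots$ and $0.798\ldots$. On $[0,1]$ it has the local maximum $0.0661\ldots$ at $t=0.237\ldots$, and the local minimum $-0.1093\ldots$ at $t=0.666\ldots$. In particular $\mu_5<0.11$. Also $\mu_3=\sqrt2/10$.

\begin{lemma}\label{lemma:lobes}
For $d\geq2$ one has $z_d<\cos(\pi/M)$ and $\mu_d<\gamma_d$. For odd $d\geq5$ one has $\mu_d<\gamma_d/3$.
\end{lemma}
\begin{proof}
Write $G(\theta)=G_d(\cos\theta)$. From \eqref{eq:G} we get $(G\sin^3\theta)'=\frac3M\sin M\theta\sin\theta$. So $G>0$ on $[0,\pi/M]$, which is the first claim. At $\theta=2\pi/M$ we have $G<0$ and $G'=-3G\cot\theta\geq0$. Hence the first positive critical point $\theta$ of $G$ satisfies $\varphi:=M\theta\in(\pi,2\pi]$.

The polynomial $G_d$ solves $(1-t^2)G_d''-5tG_d'+d(d+4)G_d=0$. It follows that $G_d^2+(1-t^2)G_d'^2/(d(d+4))$ increases on $[0,1]$. So $\mu_d=-G(\theta)$ at the critical point just found.

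Now $0\leq\cot\theta\leq1/\theta$, and $\sin\theta\geq\frac\varphi{2\pi}\sin\frac{2\pi}M$ by concavity. Thus \eqref{eq:G} gives
\[
\frac{\mu_d}{\gamma_d}\leq\frac{\pi^2}{\cos^2(\pi/M)}\cdot\frac{\varphi\cos\varphi-\sin\varphi}{\varphi^3}<\frac{0.285}{\cos^2(\pi/M)}.
\]
Here we used that the maximum of the second factor on $[\pi,2\pi]$ is $0.0287\ldots$, attained at $\varphi=5.76\ldots$. The bound is less than $1$ for $M\geq4$, and less than $1/3$ for $M\geq9$. For $d=5$ we have $\gamma_5>0.33>3\mu_5$.
\end{proof}

\begin{lemma}\label{lemma:estimates}
Let $n\geq5$, $0<\eps\leq\frac12\sin^2(\pi/n)$ and $t_j=1-j^2\eps$. Let $1\leq d\leq n$ with $d\equiv n\pmod2$.
\begin{enumerate}
\item[(A)] Unless $d=n=5$, one has $G_d(t_1)>G_d(t_3)$.
\item[(B)] If $n$ is odd, then $G_d(t_1)+2G_d(t_2)+G_d(t_3)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\eps<0.173$, so both claims are clear for $d=1$. For $d=3$, five times the sum in (B) equals
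\[
20-378\eps+2736\eps^2-6864\eps^3.
\]
This cubic is decreasing, and it is positive at $0.173$. So (B) holds for $d=3$.

Let $d\geq2$. Note that $t_3>-0.56$, and that $t_3\geq-1/8$ when $n\geq6$. In either case $t_3>-z_d$. Write $t_j=\cos\theta_j$, so that $\sin(\theta_j/2)=j\sqrt{\eps/2}$. Then
\[
\theta_j\geq j\theta_1,\qquad\theta_2\leq2\pi/n,\qquad\theta_1\leq\pi/n.
\]

\emph{Case 1: $M\theta_1\leq\pi$.} This includes all $d<n$. We have $G_d(t_1)\geq\gamma_d$. For $j=2,3$, either $t_j\geq z_d$ and $0\leq G_d(t_j)<G_d(t_1)$, or $|G_d(t_j)|\leq\mu_d$. The remaining claims follow from Lemma~\ref{lemma:lobes}.

\emph{Case 2: $M\theta_1>\pi$ and $d=n\geq6$.} Put $b=M\theta_1-\pi$, so that $0<b\leq2\pi/n\leq\pi/3$. By \eqref{eq:G}, the numbers $G_d(t_j)$ are equal, up to a common positive factor, to $r_jK(\theta_j)$, where
\[
r_j=\frac{\sin^2\theta_1}{\sin^2\theta_j}=\frac{2-\eps}{j^2(2-j^2\eps)}.
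\]
For $n\geq6$ we have $r_3\leq5/21$. For $n\geq7$ we have $r_2<0.294$ and $r_3<0.184$.

In our range $|\cot\theta_j|\leq1/\theta_j$, and $M\theta_3>3\pi$. Hence
\[
K(\theta_1)\geq\cos b-\frac{\sin b}{\pi+b}>0.29,\qquad|K(\theta_3)|\leq\sqrt{1+(3\pi)^{-2}}<1.006.
\]
For the bound $0.29$, note that the middle expression decreases in $b$ and evaluate it at $\pi/3$. Since $\frac5{21}\cdot1.006<0.29$, claim (A) follows.

For (B) we have $n\geq7$. As $2\pi+2b\leq M\theta_2\leq3\pi$, we get $K(\theta_2)\geq-\cos M\theta_2\geq-\cos2b$. So it suffices to show that
\[
K(\theta_1)-0.59\max(\cos2b,0)-0.19>0.
\]
This is clear if $b\geq\pi/4$. Otherwise put $y=\sin b$ and use $\cos b\geq1-y^2$. The left side is then at least $0.22-0.32y+0.18y^2$, which has no real zero.

\emph{Case 3: $M\theta_1>\pi$ and $d=n=5$.} Here $\eps>0.099$, and only (B) is claimed. The shape of $G_5$ recorded above, and evaluation at the endpoints, give the following lower bounds.
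\[
\begin{array}{c|rrr}
\eps&G_5(t_1)&G_5(t_2)&G_5(t_3)\\ \hline
{[0.099,\,0.110]}&0.28&-0.110&0\\
{[0.110,\,0.125]}&0.21&-0.074&-0.050\\
{[0.125,\,0.140]}&0.16&-0.036&-0.067\\
{[0.140,\,0.150]}&0.13&0&-0.067\\
{[0.150,\,0.173]}&0.06&0.020&-0.067
\end{array}
\]
In each row the sum with weights $1,2,1$ is positive.
\end{proof}

\subsection{The main theorem and its consequences}

\begin{thm}\label{thm:main}
Let $X$ be an IHS manifold of dimension $2n\geq10$. Then $X$ has no symplectic reflection.
\end{thm}
\begin{proof}
By Lemma~\ref{lemma:odd} it is enough to exclude involutions, so we place ourselves in the setting of Section~\ref{sec:inv}. By Proposition~\ref{prop:RR}, $T_j=\sum_dc_dG_d(t_j)$ with $c_d\geq0$ and $c_n>0$. By Proposition~\ref{prop:small}, Lemma~\ref{lemma:estimates} applies to every term with $d\geq1$.

Suppose that $n$ is even. The term $d=0$ does not contribute to $T_1-T_3$, so (A) gives $T_1-T_3>0$. This contradicts Proposition~\ref{prop:values}(2).

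Suppose that $n$ is odd. Then (B) and Proposition~\ref{prop:values}(3) give
\[
0\leq T_1-T_3<2(T_1+T_2)\leq2.
\]
Since $T_1-T_3$ is even and $T_1+T_2$ is an integer, we obtain
\begin{equation}\label{eq:last}
T_1=T_3,\qquad T_1+T_2=1.
\end{equation}
For $n\geq7$ the first equality contradicts (A).

It remains to treat $n=5$. As (A) holds for $d=1,3$, the equality $T_1=T_3$ forces $G_5(t_1)\leq G_5(t_3)$. We have $t_1>0.82>z_5$ and $t_3>-z_5$, and $G_5$ increases on $[z_5,1]$. So $G_5(t_1)\leq\mu_5<0.11<G_5(0.85)$. Hence $0.15<\eps<0.173$, which means that $0.3<t_2<0.4$ and $-0.56<t_3<-0.35$. In this range
\[
6G_d(t_2)+5G_d(t_3)\leq
\begin{cases}
11-69\eps&\text{if }d=1,\\
5\mu_3&\text{if }d=3,\\
6\cdot0.067+5\mu_5&\text{if }d=5.
\end{cases}
\]
All three bounds are less than $1=G_d(1)$, and therefore $6T_2+5T_3<T_0$. But \eqref{eq:last} and Proposition~\ref{prop:values}(1) give $6T_2+5T_3=6-T_1=T_0$, a contradiction.
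\end{proof}

\begin{rmk}\label{rmk:eight}
For $n=4$ our conditions are consistent. Take $\eps=1/5$ and
\[
P(t)=(1250t^4-700t^2+53)/144.
\]
This is a positive combination of $G_4$, $G_2$ and $G_0$, and $(T_0,T_1,T_2,T_3)=\frac1{16}(67,13,3,13)$. We do not know whether an IHS eightfold can have a symplectic reflection. By Lemma~\ref{lemma:odd}, its order would be a power of two.
\end{rmk}

The theorem shows that there is nothing to terminalise in a high-dimensional quotient.

\begin{cor}\label{cor:terminal}
Let $X$ be an IHS manifold of dimension at least $10$, and let $G$ be a finite group of symplectic automorphisms. Then $X/G$ is $\Q$-factorial and terminal, and its regular locus has fundamental group $G$.
\end{cor}
\begin{proof}
Quotient singularities are $\Q$-factorial. At a fixed point, the age of a symplectic element $g\neq1$ is half the codimension of its fixed locus. By Theorem~\ref{thm:main} this age is at least $2$, so $X/G$ is terminal by the Reid--Tai criterion. The regular locus is the quotient of the open set where $G$ acts freely, and that open set is simply connected.
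\end{proof}

In particular, the passage from Kummer sixfolds to manifolds of $K3^{[3]}$ type in \cite{Floccari} has no counterpart in dimension ten or more, whatever deformation types remain to be found.

\begin{cor}\label{cor:nonew}
Let $X$ be an IHS manifold of dimension at least $10$, and let $G\neq1$ be a finite group of automorphisms of $X$. Then $X/G$ is not bimeromorphic to an IHS manifold.
\end{cor}
\begin{proof}
Suppose that $X/G$ is bimeromorphic to an IHS manifold $X'$. The symplectic form of $X'$ pulls back to a $G$-invariant form, so $G$ is symplectic. Then $X/G$ and $X'$ are both terminal with trivial canonical class. On a common resolution, the volume form vanishes exactly on the divisors which are exceptional over $X/G$, and also exactly on those which are exceptional over $X'$. Hence the two spaces are isomorphic in codimension one. By Corollary~\ref{cor:terminal}, $G\cong\pi_1(X')=1$.
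\end{proof}

\end{document}
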